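\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\sfl}{\mathsf{l}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfe}{\mathsf{e}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Asymptotically stable states of rest for $3D$ compressible Euler]{Asymptotically stable states of rest for the spherically symmetric $3D$ compressible Euler equations: Global existence for all small data \& sharp thresholds for breakdown}
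\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $3D$ compressible Euler equations, without damping, external force or vacuum, have states of rest that are asymptotically stable under \emph{all} small spherically symmetric perturbations.

In our first theorem, we start from any radial entropy profile that is constant outside a ball, and we add an oscillating tail of size $\delta r^{-a}$, where $1/3<a<1/2$. Every radial perturbation of the resulting state of rest whose $H^6$ norm is at most $c/|\log\delta|$ launches a classical solution in the entire spacetime. The solution stays small, returns to rest, and scatters to a linear sound wave. No sign condition and no weighted norm is imposed. In particular, the small-data radial shock formation that occurs in a homogeneous gas is prevented by changing the entropy by an amount that is exponentially small in the size of the data. The stabilizing mechanism is dispersion created by the tail.

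In our second theorem, we show that arbitrarily small perturbations break down in finite time whenever the entropy tends to a constant and its radial derivative belongs to $L^2(dr)$. It follows that both the exponent $1/2$ and the radius $1/|\log\delta|$ are sharp, and that stable and unstable states are each dense among the asymptotically constant radial states of rest.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study spherically symmetric classical solutions to the compressible Euler equations on $\R^{1+3}$:
\begin{equation}\label{E:EULER}
(\partial_t+u\cdot\nabla)p+\varrho c^2\Div u=0,\qquad
\varrho(\partial_t+u\cdot\nabla)u+\nabla p=0,\qquad
(\partial_t+u\cdot\nabla)s=0.
\end{equation}
The unknowns are the pressure $p$, the velocity $u$ and the entropy $s$. The density $\varrho=\varrho(p,s)>0$ is a given smooth function, defined for $s\in\R$ and $p$ near a fixed value $\bar p$, and the sound speed $c>0$ is given by $c^{-2}=\partial_p\varrho$. We choose units so that $\varrho=c=1$ at $(\bar p,0)$. Our hypotheses concern the \emph{impedance} $Z:=\varrho c$:
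\[
\textup{(H1)}\quad \partial_sZ(\bar p,0)\neq0,\qquad\qquad
\textup{(H2)}\quad \partial_pZ(\bar p,0)\neq0 .
\]
(H1) says that entropy gradients reflect sound. (H2) is genuine nonlinearity, that is, failure of the null condition. Both hold for every ideal polytropic gas, for which $Z^2$ is a constant multiple of $p\varrho$.

Every radial function $\bar s$ gives a stationary solution $(\bar p,0,\bar s)$, which we call a \emph{state of rest}. We answer the following question.
\begin{quote}
Does every state of rest admit arbitrarily small radial disturbances that end in a singularity, or can a gas be nonlinearly stable?
\end{quote}

\subsection{Motivation and context}

For the homogeneous state $\bar s\equiv0$, small localized sound waves break. John \cite{John} proved this for a radial model equation, and Sideris \cite{Sideris} proved it for \eqref{E:EULER} under sign conditions. Christodoulou \cite{Chr} and Christodoulou--Miao \cite{CM} described the shock, which forms at a time $\exp(C/\eps)$ for data of size $\eps$. Klainerman--Wang--Yang--Yu \cite{KWYY} recently showed that every nontrivial compactly supported irrotational profile forms a shock once its amplitude is small enough. For variable entropy, see Godin \cite{Godin} and Chen--Young--Zhang \cite{CYZ}.

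The known open sets of global solutions rely on expansion, as in \cite{Grassin,HJ}, or on rarefaction. Our starting point is the paper of Abbrescia--Speck--Yu \cite{ASY}, which followed work of Yu \cite{Yu} and Wang \cite{Wang}. They proved global existence, to the future and the past, for an open set of radial isentropic data whose density has a $1/r$ tail of the rarefactive sign. Thus the behavior of the data at infinity can defeat the resonant nonlinearity. However, their tail has infinite acoustic energy and has to dominate the rest of the data, so that the radiation field has one sign. Their set of data is not a neighborhood of any equilibrium.

We place the tail in the entropy instead. Such a tail is stationary, and it can be far smaller than the sound wave that it controls.

The idea that a layered entropy disperses sound and may prevent shocks is not new. In one space dimension, it appears in the resonant asymptotics of Majda--Rosales--Schonbek \cite{MRS}, and in the homogenization and computations of LeVeque--Yong \cite{LY} and Ketcheson--Russo \cite{KR}. See also the work of Temple--Young \cite{TY} on time-periodic solutions. These works do not give global existence for a neighborhood of an equilibrium. To our knowledge, no state of rest of \eqref{E:EULER} on $\R^3$ was previously known to be nonlinearly stable, even in spherical symmetry.

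\subsection{Informal description of the main theorems}

\begin{theorem}[Rough version of the stability theorem; see Theorem~\ref{T:STABLE}]\label{T:ROUGH1}
Assume \textup{(H1)}. Let $s_\flat\in C_c^\infty(\R^3)$ be radial and of any size, and let $1/3<a<1/2$. For each small $\delta>0$ there is an explicit radial profile $\bar s$ with
\[
|\nabla^k(\bar s-s_\flat)|\le C_k\,\delta\,(1+|x|)^{-a}\qquad(k\geq0)
\]
and the following property. All radial data within distance $c_0/|\log\delta|$ of $(\bar p,0,\bar s)$ in $H^6(\R^3)$ launch classical solutions on all of $\R^{1+3}$. The pair $(p-\bar p,u)$ remains small in $H^6$. As $t\to\pm\infty$, it tends to zero uniformly and scatters to a solution of the linearized equations.
\end{theorem}

\begin{theorem}[Rough version of the breakdown theorem; see Theorem~\ref{T:BREAK} and Corollary~\ref{C:SHARP}]
Assume \textup{(H2)}. If $\bar s\to0$ at infinity and $\int_0^\infty|\partial_r\bar s|^2\,dr<\infty$, then there are arbitrarily small radial $C_c^\infty$ perturbations of $(\bar p,0,\bar s)$ whose solutions break down in finite time. For the states in Theorem~\ref{T:ROUGH1}, breakdown occurs for some perturbation of size $C/|\log\delta|$.
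\end{theorem}

We point out three consequences for an ideal gas.
\begin{itemize}
\item There are nontrivial smooth sound waves that exist for all $t\in\R$ and for which $p-\bar p$ and $u$ are compactly supported at each time.
\item Take any radial isentropic data of small size $\eps$, for instance data that form a shock. Keep the pressure and velocity, and replace the constant entropy by the profile with $s_\flat=0$ and $\delta=e^{-c_0/\eps}$. The new solution is global.
\item Stable and unstable states of rest are both dense among the asymptotically constant radial ones.
\end{itemize}

\begin{remark}[What is not proved]
We make no claim without spherical symmetry, where entropy gradients generate vorticity. We do not treat the endpoint $a=1/2$, and we do not claim stability for every tail with $\partial_r\bar s\notin L^2(dr)$. The phase of our tail is chosen to avoid a trapped mode.
\end{remark}

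\subsection{Overview of the analysis}

In Lagrangian variables, with the travel time $y$ as radial coordinate, the outgoing and incoming amplitudes obey, schematically,
\[
(\partial_t+\partial_y)w=qz+y^{-1}w\,\partial_tw+\cdots,\qquad
(\partial_t-\partial_y)z=-qw+\cdots,\qquad q=-2\delta y^{-a}\cos 2(y-y_c).
\]
Shocks form in a homogeneous gas because $\int dy/y$ diverges. The divergence is only logarithmic, so any summable gain on the dyadic shells $y\approx R$ is enough. Repeated reflection by $q$ shifts the wave number at time frequency $\tau$ by $-\tau q^2/(2(\tau^2-1))$. Across one shell, this produces a curved phase of size $\mu=\delta^2R^{1-2a}$, which lowers the amplitude by a power of $\mu$. Only $O(|\log\delta|)$ shells have $\mu\le1$. The proof has three parts.

\emph{Local energy decay} (Section~\ref{S:LED}). The coefficient $q$ is of Wigner--von Neumann type \cite{vNW} and is not square integrable. It reflects frequencies near $\tau=\pm1$ almost totally, and such coefficients can produce embedded eigenvalues; see \cite{Simonov} and, for the role of $L^2$ in the linear theory, \cite{DK}. We choose the phase $y_c$ so that the resonance repels waves from the center, and we prove a resolvent bound that is uniform in $\tau$ and $\delta$.

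\emph{Dispersion on one shell} (Section~\ref{S:DISP}). We treat $y$ as the evolution variable, apply a normal form, and use a $TT^*$ argument. The estimate is local to the shell, which is why the data need no weights.

\emph{Top-order estimates} (Section~\ref{S:APRIORI}). We avoid a loss of derivatives with a quadratic identity that is exact when $q''+4q=2q^3$. It is the squared-eigenfunction identity for the stationary modified KdV equation, familiar from \cite{AKNS}.

The use of local energy norms in place of decay in time goes back to Keel--Smith--Sogge \cite{KSS}; see \cite{HWY} for radial quasilinear waves. The passage from resolvent bounds to time-dependent estimates is due to Kato \cite{Kato66}.

\section{Lagrangian variables and the travel-time coordinate}\label{S:LAG}

Fix a smooth radial profile $\bar s$ that is bounded together with all its derivatives. A bar over $\varrho$, $c$ or $Z$ denotes evaluation at $(\bar p,\bar s)$. We identify radial vectorfields with their radial components.

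Consider a radial classical solution with data $(p_0,u_0,s_0)$ and initial density $\varrho_0$. Write its flow map as $\Phi(t,x)=\zeta^{1/3}x$, let $r=|x|$, and set
\[
\pi:=p\circ\Phi-\bar p,\qquad v:=\zeta^{2/3}\,u\circ\Phi,\qquad
J:=\det\nabla\Phi=\frac{\varrho_0}{\varrho(\bar p+\pi,s_0)}.
\]
The last equality is conservation of mass, together with $s\circ\Phi=s_0$. Since $|\Phi|^3=\zeta r^3$, we have
\begin{equation}\label{E:ZETA}
\partial_t\zeta=\frac{3v}{r},\qquad r\partial_r\zeta=3(J-\zeta),\qquad
\zeta(t,x)=3\int_0^1J(t,\theta x)\,\theta^2d\theta,\qquad \partial_tJ=\Div v .
\end{equation}
Moreover, $\partial_tJ=-\varrho_0Z^{-2}\partial_t\pi$, and the momentum equation reads $\varrho_0\zeta^{-2/3}\partial_t(\zeta^{-2/3}v)+\nabla\pi=0$. Hence
\begin{equation}\label{E:LAG}
(1+h_1)\partial_t\pi+\bar\varrho\bar c^2\Div v=0,\qquad
(1+h_2)\partial_tv+\tfrac12(\partial_th_2)v+\bar\varrho^{-1}\nabla\pi=0,
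\end{equation}
where
\begin{equation}\label{E:H}
1+h_1:=\frac{\varrho_0}{\bar\varrho}\,\frac{\bar Z^2}{Z^2(\bar p+\pi,s_0)},\qquad
1+h_2:=\frac{\varrho_0}{\bar\varrho}\,\zeta^{-4/3}.
\end{equation}

\begin{definition}[Travel time and rescaled unknowns]
Let $y:=\int_0^r dr/\bar c$. From now on, a prime denotes $\partial_y$. Set
\[
\chi:=r\bar Z^{-1/2},\qquad \kappa:=\frac{\chi'}{\chi}=\frac{\bar c}{r}-\frac12(\log\bar Z)',\qquad
W=(P,V):=(\chi\pi,\ r^2\chi^{-1}v).
\]
For a function $g(y)$, define
\[
\cL_gW:=(\partial_tP+V'+gV,\ \partial_tV+P'-gP).
\]
\end{definition}

Then $\|W\|_{L^2(dy)}\approx\|(\pi,v)\|_{L^2(\R^3)}$. With $h:=\mathrm{diag}(h_1,h_2)$, the system \eqref{E:LAG} becomes
\begin{equation}\label{E:W}
\cL_\kappa W+h\,\partial_tW=-\tfrac12(0,V\partial_th_2).
\end{equation}
The equation $\cL_\kappa W=0$ is the radial case of the linearized equations
\begin{equation}\label{E:LIN}
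\partial_t\pi+\bar\varrho\bar c^2\Div v=0,\qquad \bar\varrho\,\partial_tv+\nabla\pi=0 .
\end{equation}

\section{The states of rest and conventions for constants}\label{S:REST}

\subsection{Construction of the profile}
Assume (H1). Fix a radial $s_\flat\in C_c^\infty(\R^3)$, an exponent $a\in(1/3,1/2)$, and a smooth function $\vartheta$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

Let $\varrho_\flat,c_\flat$ be the density and sound speed at $(\bar p,s_\flat)$. Let $\Pi$ be the regular radial solution to
\begin{equation}\label{E:STANDING}
\varrho_\flat c_\flat^2\Div(\varrho_\flat^{-1}\nabla\Pi)+\Pi=0,\qquad \Pi(0)=1 .
\end{equation}
It describes the standing sound wave of frequency $1$. Outside the support of $s_\flat$, $r\Pi$ is a nontrivial combination of $\sin r$ and $\cos r$. We fix a zero $r_c$ of $\Pi$ beyond that support, so large that $y_c:=\int_0^{r_c}dr/c_\flat\geq1$. For $\delta>0$ and $y\geq1$, set
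\[
\eta:=\delta y^{-a},\qquad \varphi:=-2\cos2(y-y_c),\qquad q:=\eta\varphi .
\]

\begin{definition}[The profile]\label{D:PROFILE}
For $r\le r_c$, let $\bar s:=s_\flat$. For $r\geq r_c$, define $\bar s$ and $r$ as functions of $y\geq y_c$ by
\[
\log Z(\bar p,\bar s)=2\vartheta(y-y_c)\,\eta(y)\sin2(y-y_c),\qquad
r=r_c+\int_{y_c}^yc(\bar p,\bar s)\,dy .
\]
\end{definition}

By (H1), the first equation has a unique small solution when $\delta$ is small. The resulting profile is smooth, $y$ is its travel time, and $|\nabla^k(\bar s-s_\flat)|\le C_k\delta(1+r)^{-a}$ for all $k$.

\subsection{Conventions for constants}
Fix an integer $N\geq6$. In Sections~\ref{S:REST}--\ref{S:STABLE}, the constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on the equation of state and on $s_\flat,r_c,\vartheta,a,N$. They never depend on $\delta$, on the size of the data, or on the length of a time interval. We always assume that $\delta$ is sufficiently small.

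\subsection{Estimates for the coefficients}
Define
\begin{equation}\label{E:QTILDE}
\chi_1:=\chi\int_y^\infty\chi^{-2}\,dy,\qquad
\tilde q:=\frac{\chi_1'}{\chi_1}=\kappa-\frac1{\chi\chi_1},
\end{equation}
and let $\tilde q_\flat$ be the function $\tilde q$ obtained for $\delta=0$.

\begin{lemma}[The coefficients]\label{L:COEFF}
We have $r\approx\chi\approx y$ and $\chi_1\approx1$. Moreover:
\begin{enumerate}
\item $y\kappa$ is bounded in $C^1([0,1])$. For $y\geq1$,
\[
\kappa=q+O(y^{-1}),\qquad |\kappa|+|\kappa'|\lesssim y^{-a},\qquad
\kappa''+4\kappa-2\kappa^3=\frac4y+O(y^{-3a}).
\]
\item $\tilde q_\flat$ is bounded, $\tilde q=\tilde q_\flat+O(\delta)$ on $(0,y_c]$, and $\tilde q=q+O(\delta y^{-1-a})$ on $[y_c,\infty)$.
\item The system $P'=\tilde q_\flat P+iV$, $V'=-\tilde q_\flat V+iP$ has a nonzero solution with $P(0)=P(y_c)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $[0,y_c]$, the function $\chi/y$ is smooth, positive and independent of $\delta$. For $y\geq y_c$, the functions $\bar c-1$ and $\bar\varrho-1$ and all their derivatives are $O(\eta)$, and $r=y+O(y^{1-a})$. Also, $-\frac12(\log\bar Z)'-q$ and all its derivatives are $O(\eta/y)$. Thus $\kappa-q-1/y$ and its first two derivatives are $O(y^{-1-a})$ for $y\geq1$. Since $q''+4q=O(y^{-1-a})$ and $3a<1+a$, (1) follows.

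Next, $\int_y^\infty\chi^{-2}dy=\int_r^\infty\bar\varrho\,r^{-2}dr\approx1/y$, so $\chi_1\approx1$. For $y\geq y_c$, this integral is $r^{-1}(1+O(\eta))$, so $1/(\chi\chi_1)=\bar c/r+O(\eta/y)$. For $y\le y_c$, it equals $\bar\varrho(0)/r+O(1)$, so $1/(\chi\chi_1)=\bar c/r+O(1)$. On that interval it also differs by $O(\delta)$ from its value for $\delta=0$, which changes $1/(\chi\chi_1)$ by $O(\delta)$. This proves (2).

For (3), take $\delta=0$. Equation \eqref{E:STANDING} says that $\chi^{-2}(\chi^2\Pi')'+\Pi=0$. Hence $P:=\chi\Pi$ satisfies $P''+P=(\chi''/\chi)P$. Since $\chi''/\chi=\chi_1''/\chi_1=\tilde q_\flat'+\tilde q_\flat^2$, we can take $V:=-i(P'-\tilde q_\flat P)$.
\end{proof}

\section{Local energy decay for the linearized equations}\label{S:LED}

Let $R_k:=2^k$, $I_0:=(0,1]$, and $I_k:=[R_k/2,R_k]$ for $k\geq1$. On a time interval $[0,T]$, define
\[
\|W\|_{LE}:=\sup_kR_k^{-1/2}\|W\|_{L^2([0,T]\times I_k)},\qquad
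\|F\|_{LE^*}:=\sum_kR_k^{1/2}\|F\|_{L^2([0,T]\times I_k)} .
\]

\begin{proposition}[Local energy decay]\label{P:LED}
If $W\in C([0,T];H^1_0(0,\infty))\cap C^1([0,T];L^2)$, then
\[
\|W\|_{LE}\lesssim\|W(0)\|_{L^2}+\|\cL_\kappa W\|_{LE^*}.
\]
\end{proposition}

\subsection{The estimate at a fixed frequency}

\begin{lemma}\label{L:STAT}
Let $\tau\in\R$, let $W=(P,V)\in H^1((0,\infty);\mathbb C^2)$ satisfy $P(0)=0$, and set
$F:=(-i\tau P+V'+\tilde qV,\ -i\tau V+P'-\tilde qP)$. Then, uniformly in $\tau$,
\[
\mathcal S:=\sup_kR_k^{-1}\int_{I_k}|W|^2\,dy\lesssim\int_0^\infty|F||W|\,dy .
\]
\end{lemma}

\begin{proof}
By complex conjugation, we may assume that $\tau\geq0$. Set $\lambda:=|\tau-1|$, $\Lambda:=\tau^2-1$, and
\[
S:=|P|^2+|V|^2,\quad X:=|P|^2-|V|^2,\quad Y:=2\,\mathrm{Im}(\bar PV),\quad
\omega:=|F||W|+\delta(1+y)^{-3a}S .
\]
Let $D:=\int_0^\infty\omega\,dy$. Since $3a>1$, we have $D\lesssim\int|F||W|+\delta\mathcal S$, so it suffices to prove that $\mathcal S\lesssim D$. We have $X^2+Y^2\le S^2$, $S\to0$ at infinity, and
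\begin{equation}\label{E:SXY}
S'=2\tilde qX+O(\omega),\qquad X'=2\tilde qS-2\tau Y+O(\omega),\qquad Y'=2\tau X+O(\omega).
\end{equation}
By Lemma~\ref{L:COEFF}, we may replace $\tilde q$ by $q$ in \eqref{E:SXY} on $[y_c,\infty)$. There we also have $(|\eta'|+\eta^3)S\lesssim\omega$.

\medskip\noindent\textbf{Step 1: The core.}
By Gr\"onwall's inequality, $S(y)\lesssim S(\tilde y)+D$ for all $y,\tilde y\in[0,2y_c]$. It is therefore enough to prove
\begin{equation}\label{E:GOAL}
\int_R^{2R}S\,dy\lesssim RD\qquad(R\geq y_c).
\end{equation}
Averaging in $\tilde y$ also gives $\delta S(y_c)\lesssim D$.

Suppose that $\lambda\lesssim\delta$. Then on $[0,y_c]$, \eqref{E:SXY} remains true with $(\tilde q_\flat,1)$ in place of $(\tilde q,\tau)$. The initial value of $(S,X,Y)$ is a multiple of $(1,-1,0)$. By Lemma~\ref{L:COEFF}(3), the homogeneous system carries $(1,-1,0)$ at $y=0$ to a multiple of $(1,-1,0)$ at $y=y_c$. Hence
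\begin{equation}\label{E:BDRY}
|X+S|+|Y|+\delta S\lesssim D\quad\text{at }y=y_c,\qquad\text{if }\lambda\lesssim\delta .
\end{equation}

\medskip\noindent\textbf{Step 2: An almost monotone quantity.}
On $[y_c,\infty)$, let $\varphi_3:=\varphi^3-3\varphi=-2\cos6(y-y_c)$ and
\[
\cK_0:=\Big(\frac\Lambda\eta+\frac\eta2(\varphi^2-3)\Big)S-\frac12\varphi'X-\tau\varphi Y .
\]
From \eqref{E:SXY}, $\varphi''=-4\varphi$ and $\varphi_3''=-36\varphi_3$, we compute
\begin{align*}
\cK_0'&=\Lambda(1/\eta)'S+\tfrac12\eta'(\varphi^2-3)S+\eta^2\varphi_3X+O\big((1+|\Lambda|/\eta)\omega\big),\\
(\varphi_3'X+2\tau\varphi_3Y)'&=(4\tau^2-36)\varphi_3X+2q\varphi_3'S+O\big((1+\tau)\omega\big).
\end{align*}
If $\tau\geq2$, then $\eta\cK_0/\Lambda=(1+O(\eta))S$ and $(\eta\cK_0/\Lambda)'=O(\omega)$. Integrating from infinity gives $S\lesssim D$, and hence \eqref{E:GOAL}.

From now on $0\le\tau\le2$, so that $\lambda\le|\Lambda|\le3\lambda$. Set
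\[
\cK:=\cK_0+\frac{\eta^2}{36-4\tau^2}(\varphi_3'X+2\tau\varphi_3Y).
\]
Then, for an absolute constant $C_1\geq1$,
\begin{equation}\label{E:K}
\cK'=\frac{a\Lambda}{y\eta}S+O\big((1+\lambda/\eta)\omega\big),\qquad
\Big|\cK-\frac\Lambda\eta S\Big|\le C_1S .
\end{equation}

\medskip\noindent\textbf{Step 3: The propagating zone.}
Suppose that $\lambda>0$, and let $y_1$ be the least $y\geq y_c$ with $\eta(y)\le\lambda/(2C_1)$. On $[y_1,\infty)$, \eqref{E:K} gives $S/2\le\eta\cK/\Lambda\le3S/2$ and
\[
\Big(\frac{\eta\cK}\Lambda\Big)'=\frac{\eta'}\Lambda\Big(\cK-\frac\Lambda\eta S\Big)+O(\omega)=O\Big(\frac{|\eta'|}\lambda S+\omega\Big).
\]
Since $\int_{y_1}^\infty|\eta'|\,dy\le\lambda$, Gr\"onwall's inequality from infinity gives $S\lesssim D$ on $[y_1,\infty)$. If $y_1=y_c$, we are done. In all remaining cases $\lambda\lesssim\delta$, so \eqref{E:BDRY} holds.

\medskip\noindent\textbf{Step 4: The turning zone.}
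Suppose that $\lambda>0$ and $y_1>y_c$. Since $\varphi'(y_c)=0$, \eqref{E:BDRY} gives $\sgn(\Lambda)\cK(y_c)\geq-CD$. Step 3 gives $|\cK(y_1)|\lesssim D$. On $[y_c,y_1]$ we have $\lambda/\eta\le2C_1$, so integrating \eqref{E:K} yields
\begin{equation}\label{E:TURN}
\int_{y_c}^{y_1}\frac\lambda\eta\,\frac Sy\,dy\lesssim D .
\end{equation}
With Step 3, this proves \eqref{E:GOAL} for the part of the integral where $\eta\le4\lambda$.

\medskip\noindent\textbf{Step 5: The reflecting zone.}
It remains to treat the case $\eta(y_c)>4\lambda$. If $\lambda>0$, the interval $\{2\lambda\le\eta\le4\lambda\}$ lies in $[y_c,y_1]$ and has measure $a^{-1}\log2$ with respect to $dy/y$. By \eqref{E:TURN}, it contains a point $y_0$ with $S(y_0)\lesssim D$. If $\lambda=0$, let $y_0:=\infty$. Define
\[
\mathcal Q:=2\varphi X-\varphi'Y+\tfrac12\eta\varphi\varphi'S .
\]
Using $(\varphi\varphi')'=16-8\varphi^2$, we find
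\[
\mathcal Q'=8\eta S+2(1-\tau)(\varphi'X+2\varphi Y)+\tfrac12\eta'\varphi\varphi'S+\eta^2\varphi^2\varphi'X+O(\omega).
\]
On $[y_c,y_0]$ we have $\lambda\le\eta/2$, $|\varphi'X+2\varphi Y|\le4S$, $|\varphi\varphi'|\le4$ and $|\eta'|\le\eta/2$. Thus $\mathcal Q'\geq2\eta S-C\omega$. Furthermore, $|\mathcal Q(y_0)|\lesssim D$, while \eqref{E:BDRY} gives $\mathcal Q(y_c)=-4X(y_c)=4S(y_c)+O(D)$. This sign is the purpose of our choice of phase. Therefore
\[
S(y_c)+\int_{y_c}^{y_0}\eta S\,dy\lesssim D .
\]
The first equation in \eqref{E:SXY} now gives $S\lesssim D$ on $[y_c,y_0]$, which completes the proof of \eqref{E:GOAL}.
\end{proof}

\subsection{Proof of Proposition~\ref{P:LED}}
Write $\cL_{\tilde q}=\partial_t+\cA$. Since $\tilde q$ is bounded, $\cA$ is skew-adjoint on $L^2$ with domain $H_0^1\times H^1$. If $\nu>0$ and $W=(\cA+\nu-i\tau)^{-1}F$, then $\nu\|W\|_{L^2}^2\le\int|F||W|$. Applying Lemma~\ref{L:STAT} with source $F-\nu W$, we obtain
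\[
\|1_{I_k}(\cA+\nu-i\tau)^{-1}1_{I_l}\|_{L^2\to L^2}\lesssim(R_kR_l)^{1/2}.
\]
Now let $\cL_{\tilde q}W=F$ and $W(0)=0$, with $F$ extended by zero after time $T$. Applying Plancherel's theorem to $1_{t>0}e^{-\nu t}W$ and letting $\nu\to0$, we get $\|W\|_{LE}\lesssim\|F\|_{LE^*}$. The energy identity then gives $\|W(T)\|_{L^2}\lesssim\|F\|_{LE^*}$. The dual of this bound is $\|e^{-t\cA}W_0\|_{LE}\lesssim\|W_0\|_{L^2}$. This proves the desired estimate for $\cL_{\tilde q}$.

We pass to $\cL_\kappa$ by a Darboux transformation. Define
\[
\mathcal Df:=f-\frac1{\chi_1}\int_y^\infty\frac f\chi\,dy .
\]
By Hardy's inequality, $\mathcal D$ is bounded on $L^2$. It maps functions supported in $I_k$ to functions supported in $(0,R_k]$, so it is also bounded on $LE^*$. Given $W=(P,V)$ as in the proposition, let $\tilde V:=\mathcal DV$. From \eqref{E:QTILDE} and $P'-\kappa P=\chi(P/\chi)'$, we obtain
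\[
\tilde V'+\tilde q\tilde V=V'+\kappa V,\qquad \mathcal D(P'-\kappa P)=P'-\tilde qP .
\]
Thus $(P,\tilde V)$ lies in the domain of $\cA$, and if $\cL_\kappa W=(F_1,F_2)$, then $\cL_{\tilde q}(P,\tilde V)=(F_1,\mathcal DF_2)$. This bounds $P$ and $\tilde V$ in $LE$. The first identity also gives $(\chi(\tilde V-V))'=\tilde V/\chi_1$, so
\[
V=\tilde V-\frac1\chi\int_0^y\frac{\tilde V}{\chi_1}\,dy .
\]
Hardy's inequality on $(0,R_k)$ yields $\|V\|_{LE}\lesssim\|\tilde V\|_{LE}$. \qed

\section{Dispersion on a dyadic shell}\label{S:DISP}

Set
\begin{equation}\label{E:GAMMA}
\mu_k:=\delta^2R_k^{1-2a},\qquad \gamma_k:=\min\{1,\mu_k^{-1/22}\},\qquad L:=|\log\delta| .
\end{equation}
Since $a<1/2$, we have $\sum_k\gamma_k^{1/2}\lesssim L$.

\begin{proposition}[Dispersive gain]\label{P:DISP}
Let $k\geq1$, and write $I,R,\mu,\gamma$ for $I_k,R_k,\mu_k,\gamma_k$. Let $W$ be smooth on $[0,T]\times I$, let $F:=\cL_qW$, and assume that on this set
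\[
\|(W,\partial_tW)\|_{L^\infty_{t,y}}+\|(W,\partial_tW,RF)\|_{L^\infty_tL^2_y}+R^{-1/2}\|(W,RF)\|_{L^2_{t,y}}\le1 .
\]
Then
\begin{equation}\label{E:DISP}
\int_I\sup_t|W|^2\,dy+\int_0^T\!\!\int_I|W|^4\,dy\,dt\lesssim\gamma R .
\end{equation}
\end{proposition}

\begin{proof}
The left-hand side is at most $2R$, so we may assume that $\mu=\gamma^{-22}$ is large. Note that $\mu\le R$. Since $3a>1$, we also have $\eta^3\lesssim R^{-1}$ and $\eta\lesssim\mu^{-1}$ on $I$.

\medskip\noindent\textbf{Step 1: Localization in time.}
Let $\ell:=\gamma R\geq\gamma^{-1}$. By the $L^\infty_{t,y}$ and $L^\infty_tL^2_y$ bounds and the fundamental theorem of calculus in $t$, a time interval of length at most $2\ell$ contributes $O(\ell)$ to the left-hand side of \eqref{E:DISP}. We may thus assume that $T>2\ell$ and multiply $W$ by a cutoff that is supported in $(0,T)$, equals $1$ on $[\ell,T-\ell]$, and has derivative $O(\ell^{-1})$. We keep the names $W$ and $F=\cL_qW$. These functions are now defined for $t\in\R$. The bounds for $W$ persist up to constants, and
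\begin{equation}\label{E:FCUT}
\|F\|_{L^2_{t,y}}\lesssim\ell^{-1/2},\qquad \|F\|_{L^\infty_tL^2_y}\lesssim\ell^{-1}\le\gamma .
\end{equation}
Let $w:=P+V$ and $z:=P-V$. With the convention $w=\int e^{-i\tau t}\hat w\,d\tau$, we have
\begin{equation}\label{E:WZ}
\hat w'=i\tau\hat w+q\hat z+\hat F_+,\qquad \hat z'=-i\tau\hat z+q\hat w+\hat F_-,\qquad F_\pm:=F_2\pm F_1 .
\end{equation}

\medskip\noindent\textbf{Step 2: The exceptional frequencies are pointwise small.}
Let $\psi\in C_c^\infty((-2,2))$ equal $1$ on $[-1,1]$. The multiplier $1-\psi(\gamma\tau)$ maps $W$ to a function bounded by $C\gamma\|\partial_tW\|_{L^\infty}\lesssim\gamma$.

For $n\in\{0,1,-1\}$, let $w_n$ be the image of $w$ under the multiplier $\psi((\tau-n)/\gamma)$. This multiplier has norm $O(1)$ on $L^\infty_tL^2_y$, and its product with $\tau-n$ has norm $O(\gamma)$. By \eqref{E:FCUT} and \eqref{E:WZ}, $\|(e^{-iny}w_n)'\|_{L^\infty_tL^2_y}\lesssim\gamma$. The Sobolev inequality on $I$ gives $|w_n|^2\lesssim R^{-1}+\gamma\lesssim\gamma$. The same holds for $z$, using $e^{iny}$.

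Thus $W=W_{\rm d}+O(\gamma^{1/2})$, where $W_{\rm d}$ is the image of $W$ under a bounded multiplier supported in
\[
\Omega:=\{\tau:\ \gamma\le|\tau|\le2/\gamma,\ \ ||\tau|-1|\geq\gamma\}.
\]
In particular, $|W|^2\lesssim\gamma+|W_{\rm d}|^2$ and $|W|^4\lesssim\gamma|W|^2+|W_{\rm d}|^4$. So \eqref{E:DISP} will follow from
\begin{equation}\label{E:WD}
\sup_{y\in I}\int_\R|W_{\rm d}|^2\,dt\lesssim\gamma^{-4},\qquad
\int_I\sup_t|W_{\rm d}|^2\,dy\lesssim\gamma^5R .
\end{equation}

\medskip\noindent\textbf{Step 3: A normal form.}
From now on, $\hat w$ and $\hat z$ refer to $W_{\rm d}$. On $\Omega$, the quantity $\Lambda=\tau^2-1$ satisfies $|\Lambda|\geq\gamma(1+|\tau|)$. Define
\[
\alpha:=\frac{q^2}{8\Lambda},\qquad \beta:=-\frac\eta{4\Lambda}(2i\tau\varphi+\varphi'),\qquad
A_+:=(1+\alpha)\hat w+\beta\hat z,\qquad A_-:=(1+\alpha)\hat z+\bar\beta\hat w .
\]
Then $|\alpha|+|\beta|\lesssim\eta/\gamma\ll1$, and
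\[
\beta'-2i\tau\beta+q=\frac{\eta'}\eta\beta,\qquad
\alpha'+\beta q=-\frac{i\tau q^2}{2\Lambda}+\frac{\eta\eta'\varphi^2}{4\Lambda}.
\]
By \eqref{E:WZ}, $A_+'-i\tau A_+=(\alpha'+\beta q)\hat w+(\beta'-2i\tau\beta+q+\alpha q)\hat z+O(|\hat F|)$, and similarly for $A_-$. Hence
\begin{equation}\label{E:NF}
A_\pm'=\pm i\Big(\tau-\frac{\tau q^2}{2\Lambda}\Big)A_\pm+E_\pm,\qquad
|E_\pm|\lesssim\gamma^{-2}R^{-1}|\hat W|+|\hat F| .
\end{equation}
By Cauchy--Schwarz and \eqref{E:FCUT}, $\|E_\pm\|_{L^1_yL^2_\tau}\lesssim\gamma^{-2}$. There is a point $y_*\in I$ with $\|A_\pm(y_*)\|_{L^2_\tau}\lesssim1$. Integrating \eqref{E:NF} from $y_*$ proves the first bound in \eqref{E:WD}.

\medskip\noindent\textbf{Step 4: The maximal estimate.}
Let $m(y):=\frac12\int_{y_*}^yq^2\,dy$ and
\[
\mathcal Uf(t,y):=\int_\Omega e^{i\tau(y-t)-im(y)\tau/\Lambda}f(\tau)\,d\tau .
\]
On each of the four intervals that make up $\Omega$,
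\[
|\partial_\tau^2(\tau/\Lambda)|=\frac{2|\tau|(\tau^2+3)}{|\Lambda|^3}\gtrsim\gamma^3 .
\]
Van der Corput's lemma \cite[Ch.~VIII]{Stein} states that $|\int e^{i\phi}d\tau|\lesssim(\inf|\partial_\tau^2\phi|)^{-1/2}$ on any interval. Hence the kernel of $\mathcal U\mathcal U^*$ is bounded, uniformly in the two time variables, by
\[
C\min\big\{\gamma^{-1},\ (\gamma^3|m(y)-m(\tilde y)|)^{-1/2}\big\}.
\]
For $|y-\tilde y|\geq2$, we have $|m(y)-m(\tilde y)|\gtrsim\mu|y-\tilde y|/R$. Schur's test in $y$ gives
\[
\|\mathcal U\|^2_{L^2_\tau\to L^2_yL^\infty_t}\lesssim\gamma^{-1}+\gamma^{-3/2}\mu^{-1/2}R\lesssim\gamma^9R .
\]
By Duhamel's formula for \eqref{E:NF} and Minkowski's inequality, the inverse Fourier transform of $A_+$ has squared $L^2_yL^\infty_t$ norm $O(\gamma^9R\cdot\gamma^{-4})$. The same holds for $A_-$, after replacing $(\tau,t)$ by $(-\tau,-t)$. Finally, by Cauchy--Schwarz on $\Omega$, the differences $A_+-\hat w$ and $A_--\hat z$ contribute $O(\gamma^{-3}\eta^2R)$, which is smaller. This proves the second bound in \eqref{E:WD}.
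\end{proof}

\section{Bootstrap assumptions and a priori estimates}\label{S:APRIORI}

\subsection{The bootstrap assumption}
Let $\bar s$ be as in Definition~\ref{D:PROFILE}. In this section, we consider a radial solution on $[0,T]$ for which $(p-\bar p,u,s-\bar s)$ belongs to every Sobolev space, and we set
\[
\eps:=\|(p_0-\bar p,u_0,s_0-\bar s)\|_{H^N(\R^3)} .
\]
Write $U:=(\pi,v)$ and $f^{(j)}:=\partial_t^jf$. Define
\[
\cH(t):=\sum_{j=0}^N\|U^{(j)}(t)\|_{H^{N-j}(\R^3)},\qquad \Psi_j:=W^{(j+2)}+W^{(j)} .
\]
The combination $\Psi_j$ suppresses the resonant frequencies $\tau=\pm1$, and it obeys a better estimate than $W^{(j)}$. Our controlling quantity is
\begin{equation}\label{E:M}
\begin{split}
M:={}&\eps+\sup_{[0,T]}\cH+\sum_{j=0}^N\Big(\|W^{(j)}\|_{LE}+\sup_{y\geq1}y^{-1/3}\|W^{(j)}(\cdot,y)\|_{L^2(0,T)}\Big)\\
&+\sum_{j=1}^{N-2}\sup_{y\geq1}\|\Psi_j(\cdot,y)\|_{L^2(0,T)} .
\end{split}
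\end{equation}
We assume that, for a sufficiently small constant $c_1$,
\begin{equation}\label{E:BOOT}
LM\le c_1 .
\end{equation}

\begin{proposition}[The main a priori estimate]\label{P:MAIN}
Under \eqref{E:BOOT}, we have $M\lesssim B$, where $B^2:=\eps^2+LM^3$.
\end{proposition}

The rest of this section contains the proof.

\subsection{Preliminary estimates}

\begin{lemma}[Time derivatives control all derivatives]\label{L:ELL}
We have $\cH(0)\lesssim\eps$ and $\cH\lesssim\sum_{j\le N}\|W^{(j)}\|_{L^2(dy)}$. Moreover,
\begin{equation}\label{E:HSOB}
\sum_{j=0}^N\|\partial_t^j(J-1,\zeta-1,h)\|_{H^{N-j}}+\|\nabla\Phi-\mathrm{Id}\|_{H^N}\lesssim\eps+\cH .
\end{equation}
\end{lemma}

\begin{proof}
The quantities $J-1$, $h_1$ and $\varrho_0/\bar\varrho-1$ are smooth functions of $(\pi,p_0-\bar p,s_0-\bar s,\bar s)$ that vanish when the first three arguments do. The averaging operator in \eqref{E:ZETA} commutes with $\partial_t$. It is bounded on every $H^k$, because $\|f(\theta\,\cdot)\|_{H^k}\le\theta^{-3/2}\|f\|_{H^k}$ for $0<\theta\le1$. The usual Sobolev product and composition estimates now bound the sum in \eqref{E:HSOB}.

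The field $\Xi:=(\zeta-1)x$ is curl-free and has divergence $3(J-1)$, so $\|\nabla\Xi\|_{H^N}\lesssim\|J-1\|_{H^N}$. The rest of \eqref{E:HSOB} follows from
$\nabla\Phi=\zeta^{1/3}\mathrm{Id}+\frac13\zeta^{-2/3}(\nabla\Xi-(\zeta-1)\mathrm{Id})$.

Since $v$ is curl-free, $\nabla U$ is controlled in $H^k$ by $\nabla\pi$ and $\Div v$. Thus \eqref{E:LAG} and \eqref{E:HSOB} give
\[
\|U^{(j)}\|_{H^{k+1}}\lesssim\|U^{(j)}\|_{H^k}+\|U^{(j+1)}\|_{H^k}+M\cH\qquad(j+k\le N-1).
\]
We induct on $k$ and absorb $M\cH$. Finally, $\zeta(0)=1$ and $U(0)=(p_0-\bar p,u_0)$. Solving \eqref{E:LAG} successively for the $U^{(j)}(0)$ gives $\cH(0)\lesssim\eps$.
\end{proof}

The radial Sobolev inequality $r|f|\lesssim\|f\|_{H^1(\R^3)}$ gives
\begin{equation}\label{E:RADSOB}
|W^{(j)}|\lesssim\cH\qquad(j\le N-1).
\end{equation}
We introduce the majorants
\[
\sfm:=\sum_{j\le N}|W^{(j)}|,\qquad \sfl:=\sum_{j\le N-3}|W^{(j)}|,\qquad
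\sfd:=r\sum_{i\le1}|\nabla^i(p_0-\bar p,s_0-\bar s)|,
\]
\[
\sfa:=M\quad(y<1),\qquad \sfa:=y^{-1}(\sfl+\sfd)+My^{-3/2}\quad(y\geq1).
\]
Note that $\|\sfd\|_{L^2(dy)}+\|\sfd\|_{L^\infty}\lesssim\eps$ and $\sfa\lesssim M/(1+y)$.

\begin{lemma}[The commuted equations]\label{L:COMM}
We have $|h|+|\partial_th|+|h'|\lesssim\sfa$, and
\begin{equation}\label{E:COMM}
\cL_\kappa W^{(j)}+h\,\partial_tW^{(j)}=O(\sfa\sfm)\qquad(0\le j\le N).
\end{equation}
In particular, $\cL_\kappa W^{(j)}=O(\sfa\sfm)$ for $j\le N-1$.
\end{lemma}

\begin{proof}
For $y<1$, the first claim follows from \eqref{E:HSOB} and Sobolev embedding. For $y\geq1$, \eqref{E:ZETA} gives $|\zeta-1|\lesssim r^{-3/2}\|J-1\|_{L^2}\lesssim Mr^{-3/2}$, $|\partial_r\zeta|\lesssim Mr^{-2}$ and $|\partial_t\zeta|\lesssim|v|/r$. Equation \eqref{E:LAG} gives $|\nabla\pi|\lesssim|\partial_tv|+|v|$. The claim now follows from \eqref{E:H}.

Apply $\partial_t^j$ to \eqref{E:W}. The coefficient $h_1$ depends on $t$ only through $\pi$, and $h_2$ only through $\zeta$. By the chain rule and $\partial_t\zeta=3v/r$, every term on the right-hand side of \eqref{E:COMM} is a bounded function times one of the products
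\[
r\prod_{i=1}^n\pi^{(l_i)},\qquad r^2\prod_{i=1}^n\frac{v^{(l_i)}}r,\qquad
\text{where }n\geq2,\quad l_i\le N,\quad \sum l_i\le N+1 .
\]
Since $N\geq6$, at most one $l_i$ exceeds $N-3$. The factor of highest order, together with the prefactor, is $O(\sfm)$. Each other factor is $O(\sfa)$. For $y<1$, we use here that $|v^{(l)}|/r\le\|\nabla v^{(l)}\|_{L^\infty}\lesssim\|v^{(l)}\|_{H^3}$.
\end{proof}

\subsection{The nonlinear terms}

\begin{lemma}[The key bilinear estimate]\label{L:KEY}
We have $\|\sfa\sfm\|_{LE^*}\lesssim LM^2$. Consequently, $\int_0^T\!\int_0^\infty\sfa\sfm^2\,dy\,dt\lesssim LM^3$.
\end{lemma}

\begin{proof}
The interval $I_0$ contributes $O(M^2)$. Let $k\geq1$. On $[0,T]\times I_k$, Lemmas~\ref{L:COEFF} and \ref{L:COMM} give $\cL_qW^{(j)}=O(\sfm/R_k)$ for $j\le N-3$. By \eqref{E:M} and \eqref{E:RADSOB}, Proposition~\ref{P:DISP} applies to $W^{(j)}/(CM)$. Hence, on this set,
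\[
\|\sfl\|_{L^2_yL^\infty_t}\lesssim M(\gamma_kR_k)^{1/2},\qquad \|\sfl^2\|_{L^2_{t,y}}\lesssim M^2(\gamma_kR_k)^{1/2}.
\]
Since $\sfm\lesssim\sfl+\sum_{j=1}^{N-2}|\Psi_j|$ and $\|\Psi_j\|_{L^\infty_yL^2_t}\le M$, we get $\|\sfl\sfm\|_{L^2_{t,y}}\lesssim M^2(\gamma_kR_k)^{1/2}$. Also,
$\|\sfd\sfm\|_{L^2_{t,y}}\le\|\sfd\|_{L^2_y}\|\sfm\|_{L^\infty_yL^2_t}\lesssim M^2R_k^{1/3}$. Therefore
\[
R_k^{1/2}\|\sfa\sfm\|_{L^2([0,T]\times I_k)}\lesssim M^2\big(\gamma_k^{1/2}+R_k^{-1/6}+R_k^{-1/2}\big).
\]
Summing in $k$ proves the first bound. The second follows from it and $\|\sfm\|_{LE}\le M$.
\end{proof}

\subsection{Energy estimates and below-top-order local energy estimates}
Take the scalar product of \eqref{E:COMM} with $W^{(j)}$ and integrate. The terms containing $\kappa$ cancel, and $W^{(j)}$ vanishes at $y=0$. Hence
\[
\frac d{dt}\int_0^\infty(1+h)W^{(j)}\cdot W^{(j)}\,dy\lesssim\int_0^\infty\sfa\sfm^2\,dy .
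\]
Lemmas~\ref{L:ELL} and \ref{L:KEY} give $\cH\lesssim B$. For $j\le N-1$, Proposition~\ref{P:LED} gives $\|W^{(j)}\|_{LE}\lesssim\eps+LM^2$, and $LM^2\le B$ by \eqref{E:BOOT}. Thus
\begin{equation}\label{E:LOW}
\sup_{[0,T]}\cH+\sum_{j\le N-1}\|W^{(j)}\|_{LE}\lesssim B .
\end{equation}

\subsection{Top-order estimates}
For each $j$, write $W^{(j)}=(P,V)$ temporarily, and define the following functions of $y$:
\begin{align*}
S_j&:=\int_0^T(P^2+V^2)\,dt,& \tilde S_j&:=\int_0^T\big((1+h_1)P^2+(1+h_2)V^2\big)\,dt,\\
X_j&:=\int_0^T(P^2-V^2)\,dt,& Y_j&:=\int_0^T(P\partial_tV-V\partial_tP)\,dt .
\end{align*}
We have $\tilde S_j=(1+O(M/(1+y)))S_j$, $|X_j|\le S_j$ and $|Y_j|\le(S_jS_{j+1})^{1/2}$. Errors will be measured by
\[
\sfe(y):=\sfm^2(0,y)+\sfm^2(T,y)+\int_0^T\sfa\sfm^2\,dt .
\]
By \eqref{E:LOW} and Lemma~\ref{L:KEY}, $\int_0^\infty\sfe\,dy\lesssim B^2$.

\begin{lemma}[Radial evolution equations]\label{L:SIDE}
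For $j\le N$, we have $\tilde S_j'=2\kappa X_j+O((1+|\kappa|)\sfe)$. For $j\le N-1$,
\[
S_j'=2\kappa X_j+O(\sfe),\qquad X_j'=2\kappa S_j-2Y_j+O(\sfe),\qquad Y_j'=2X_{j+1}+O(\sfe).
\]
\end{lemma}

\begin{proof}
By \eqref{E:COMM},
\[
P'=\kappa P-(1+h_2)\partial_tV+O(\sfa\sfm),\qquad V'=-\kappa V-(1+h_1)\partial_tP+O(\sfa\sfm).
\]
The $y$-derivative of the integrand of $\tilde S_j$ is therefore
\[
2\kappa(P^2-V^2)-2(1+h_1)(1+h_2)\partial_t(PV)+O\big((1+|\kappa|)\sfa\sfm^2\big).
\]
We integrate the middle term by parts in $t$. For $j\le N-1$, the terms containing $h$ are themselves $O(\sfa\sfm)$, and the equations for $S_j$ and $X_j$ follow directly. For $Y_j$, we use
\[
(P\partial_tV-V\partial_tP)'=2(P'\partial_tV-V'\partial_tP)+\partial_t(PV'-VP').
\]
The first term on the right is $2\kappa\,\partial_t(PV)+2(\partial_tP)^2-2(\partial_tV)^2+O(\sfa\sfm^2)$. In the second, $PV'-VP'=-2\kappa PV+O(\sfm^2)$. The terms containing $\kappa$ cancel.
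\end{proof}

\medskip\noindent\textbf{An almost conserved quantity.}
For $1\le j\le N-1$ and $y\geq1$, let
\[
\cM_j:=\tilde S_{j+1}+\Big(\frac{\kappa^2}2-1\Big)S_j-\frac{\kappa'}2X_j-\kappa Y_j+\frac1yY_{j-1}.
\]
Lemmas~\ref{L:SIDE} and \ref{L:COEFF} give
\[
\cM_j'=-\frac12\Big(\kappa''+4\kappa-2\kappa^3-\frac4y\Big)X_j-\frac{Y_{j-1}}{y^2}+O(\sfe)
=O\big(y^{-3a}(S_j+S_{j-1})+\sfe\big).
\]
By \eqref{E:LOW} and $3a>1$, the right-hand side has integral $O(B^2)$ over $[1,\infty)$. Since $T$ is finite, $\cM_j$ is integrable, so its limit at infinity is zero. Hence
\begin{equation}\label{E:MJ}
|\cM_j|\lesssim B^2\qquad(y\geq1).
\end{equation}

\medskip\noindent\textbf{Estimates for $y\geq1$.}
Taking $j=N-1$ in \eqref{E:MJ} and absorbing $\kappa Y_{N-1}$, we get $S_N\lesssim B^2+S_{N-1}+S_{N-2}$. With \eqref{E:LOW}, this shows that $\int_{I_k}S_j\,dy\lesssim R_kB^2$ for all $j\le N$ and $k\geq1$. The equation for $\tilde S_j$ then gives
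\[
\sup_{I_k}S_j\lesssim(R_k^{-1}+R_k^{-a})\int_{I_k}S_j\,dy+B^2 .
\]
Since $a>1/3$, we conclude that
\begin{equation}\label{E:SUP}
S_j\lesssim y^{2/3}B^2\qquad(j\le N,\ y\geq1).
\end{equation}

\medskip\noindent\textbf{Estimates near the center.}
On $(0,1]$, Lemma~\ref{L:SIDE} gives
\[
(y\tilde S_N-y\kappa Y_{N-1})'=\tilde S_N-(y\kappa)'Y_{N-1}+O(\sfe).
\]
The quantity in parentheses on the left vanishes at $y=0$, and it is $O(B^2)$ at $y=1$ by \eqref{E:SUP}. We integrate and use Lemma~\ref{L:COEFF}(1), Cauchy--Schwarz and \eqref{E:LOW} to get $\int_0^1S_N\,dy\lesssim B^2$. Altogether, $\|W^{(N)}\|_{LE}\lesssim B$.

\medskip\noindent\textbf{Estimates for $\Psi_j$.}
Let $1\le j\le N-2$ and $y\geq1$. Write $\Psi_j=(\Psi^P,\Psi^V)$ and $\|\Psi_j\|:=\|\Psi_j(\cdot,y)\|_{L^2(0,T)}$. We integrate by parts in $t$. The boundary terms are $O(B^2)$ by \eqref{E:RADSOB} and \eqref{E:LOW}, so
\begin{align*}
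S_{j+2}-2S_{j+1}+S_j&=\|\Psi_j\|^2+O(B^2),\\
X_{j+1}-X_j&=-\int_0^T\big(P^{(j)}\Psi^P-V^{(j)}\Psi^V\big)\,dt+O(B^2),\\
Y_{j+1}-Y_j&=\int_0^T\big(P^{(j+1)}\Psi^V-V^{(j+1)}\Psi^P\big)\,dt .
\end{align*}
By Lemma~\ref{L:COEFF} and \eqref{E:SUP}, $(\kappa^2+\kappa'^2+y^{-1})S_i\lesssim B^2$ for all $i\le N$. Therefore
\[
\cM_{j+1}-\cM_j=\|\Psi_j\|^2+O(B\|\Psi_j\|+B^2),
\]
and \eqref{E:MJ} gives $\|\Psi_j\|\lesssim B$. We have now bounded every term in \eqref{E:M}, which proves Proposition~\ref{P:MAIN}. \qed

\section{The stability theorem}\label{S:STABLE}

\subsection{Statement of the theorem}

\begin{theorem}[Global existence, asymptotic stability and scattering]\label{T:STABLE}
Assume \textup{(H1)}. Fix a radial $s_\flat\in C_c^\infty(\R^3)$, $a\in(1/3,1/2)$ and an integer $N\geq6$. There are $\delta_0,c_0,C_0>0$ with the following property. Let $0<\delta\le\delta_0$, let $\bar s$ be the profile of Definition~\ref{D:PROFILE}, and let $(p_0,u_0,s_0)$ be radial data with
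\[
\eps:=\|(p_0-\bar p,u_0,s_0-\bar s)\|_{H^N(\R^3)}\le\frac{c_0}{|\log\delta|}.
\]
\begin{enumerate}
\item (\textbf{Global existence}). The equations \eqref{E:EULER} have a unique solution with these data such that $(p-\bar p,u,s-\bar s)\in C(\R;H^N)$.
\item (\textbf{Stability}). For all $t\in\R$,
$\|(p-\bar p,u)(t)\|_{H^N}+\|s(t)-\bar s\|_{W^{1,\infty}}\le C_0\eps$.
\item (\textbf{Return to rest}). As $t\to\pm\infty$, $(p-\bar p,u)\to0$ in $W^{N-2,\infty}(\R^3)$, and $s(t)$ converges uniformly.
\item (\textbf{Scattering}). There are finite-energy solutions $(\pi_\pm,v_\pm)$ to \eqref{E:LIN} such that
\[
\|(p-\bar p,u)(t)-(\pi_\pm,v_\pm)(t)\|_{L^2(\R^3)}\to0\qquad\text{as }t\to\pm\infty .
\]
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{T:STABLE}}
By the symmetry $(t,u)\mapsto(-t,-u)$, it suffices to treat $t\geq0$. In the unknowns $(p-\bar p,u,s-\bar s)$, \eqref{E:EULER} is a symmetric hyperbolic system whose coefficients depend smoothly on $x$, with bounded derivatives. We use the standard local theory \cite{Kato75,Majda}: for $k\geq3$, $H^k$ data launch a unique local solution in $C_tH^k$, and the solution continues in $H^k$ as long as it remains bounded in $W^{1,\infty}$ with $(p,s)$ in a compact subset of the domain of $\varrho$.

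\medskip\noindent\textbf{Global existence and stability.}
Suppose first that the perturbation belongs to every Sobolev space. Then $M$ is a continuous function of $T$, and $M\lesssim\eps$ at $T=0$. While \eqref{E:BOOT} holds, Proposition~\ref{P:MAIN} gives $M^2\lesssim\eps^2+c_1M^2$, so $M\lesssim\eps$. If $c_0$ is small, this strictly improves \eqref{E:BOOT}. Hence $M\lesssim\eps$ on the whole interval of existence.

By \eqref{E:HSOB}, $\|\nabla\Phi-\mathrm{Id}\|_{H^N}\lesssim\eps$. Composition with $\Phi^{-1}$ is therefore bounded on $H^N$, and $\|(p-\bar p,u)\|_{H^N}\lesssim\|U\|_{H^N}\lesssim\eps$. The bound $|\zeta-1|\lesssim\eps(1+r)^{-3/2}$ gives
\begin{equation}\label{E:DISPL}
|\Phi(t,x)-x|\lesssim\eps(1+r)^{-1/2}.
\end{equation}
Since $s=s_0\circ\Phi^{-1}$, we also get $\|s-\bar s\|_{W^{1,\infty}}\lesssim\eps$. This proves (2), and the continuation criterion gives (1). In addition, on $[0,\infty)$,
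\begin{equation}\label{E:FINAL}
\|W\|_{LE}\lesssim\eps,\qquad \|\cL_\kappa W\|_{LE^*}\lesssim L\eps^2 .
\end{equation}
For general $H^N$ data, mollify the perturbation with a radial kernel. On bounded time intervals, the approximate solutions are bounded in $H^N$ and Cauchy in $L^2$, so they converge in $C^2$. The limit is the solution given by the local theory, and it inherits (2), \eqref{E:DISPL} and \eqref{E:FINAL}.

\medskip\noindent\textbf{Return to rest.}
For each $R$, the function $t\mapsto\int_0^R|W|^2dy$ is integrable by \eqref{E:FINAL} and has bounded derivative. So it tends to zero. Since $U$ is uniformly Lipschitz in $x$ and $|U|\lesssim\eps/r$, it follows that $U\to0$ uniformly, and so does $(p-\bar p,u)$. Interpolation with the bound in $H^N\subset C^{N-2,1/2}$ gives convergence in $W^{N-2,\infty}$. Next, $J\to\varrho_0/\varrho(\bar p,s_0)$ uniformly. By \eqref{E:ZETA} and \eqref{E:DISPL}, $\Phi$ converges uniformly, and hence so does $s_0\circ\Phi^{-1}$.

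\medskip\noindent\textbf{Scattering.}
Let $\mathcal G(t)$ be the unitary group on $L^2(dy)$ given by the radial solutions of \eqref{E:LIN}. Proposition~\ref{P:LED} and density give $\|\mathcal G(t)W_0\|_{LE}\lesssim\|W_0\|_{L^2}$. By duality and Duhamel's formula, $\|\mathcal G(-t_2)W(t_2)-\mathcal G(-t_1)W(t_1)\|_{L^2}$ is bounded by a constant times the $LE^*$ norm of $\cL_\kappa W$ on $[t_1,t_2]$. By \eqref{E:FINAL}, this tends to zero as $t_1,t_2\to\infty$. Thus $U$ scatters in $L^2$. Finally, \eqref{E:DISPL} gives
\[
\|U-(p-\bar p,u)\|_{L^2}\lesssim\big\|(1+r)^{-1/2}(|\nabla p|+|\nabla u|+|u|)\big\|_{L^2},
\]
which tends to zero by (2) and (3). \qed

\section{The breakdown theorem}

\subsection{Statement of the theorem}
Assume (H2). Fix $f\in C_c^\infty((-2,0))$ with $|f|\le1$ and $f(-1)=\sgn\partial_pZ(\bar p,0)$.

\begin{theorem}[Breakdown across a weakly layered region]\label{T:BREAK}
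There are $c_*\in(0,1/3)$ and $C_*>0$, depending only on the equation of state, with the following property. Let $\bar s$ be a smooth radial profile that is bounded together with all its derivatives. Let $0<\eps\le c_*$, $r_0\geq1/c_*$ and $R_*:=r_0e^{C_*/\eps}$, and assume that
\begin{equation}\label{E:QUIET}
\sup_{[r_0-1,R_*]}|\bar s|+\int_{r_0-1}^{R_*}|\partial_r\bar s|^2\,dr<c_* .
\end{equation}
Then the classical solution with data $(p_0,u_0,s_0)=(\bar p,\ \eps r^{-1}f(r-r_0),\ \bar s)$ has a finite future lifespan.
\end{theorem}

Note that $\|u_0\|_{H^k(\R^3)}\le C_k\eps$, uniformly in $r_0$.

Let $\mathcal X$ be the Fr\'echet space of smooth radial profiles that tend to zero at infinity together with all their derivatives, with the topology of uniform convergence of each derivative. Call $\bar s\in\mathcal X$ \emph{stable} if conclusions (1)--(4) of Theorem~\ref{T:STABLE} hold for all sufficiently small radial $H^N$ perturbations. Call it \emph{unstable} if some sequence of radial $C_c^\infty$ perturbations tends to zero in every Sobolev space and launches solutions with finite lifespan.

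\begin{corollary}[Sharpness and density]\label{C:SHARP}
Assume \textup{(H2)}, and also \textup{(H1)} wherever Definition~\ref{D:PROFILE} or stability is mentioned.
\begin{enumerate}
\item Every $\bar s\in\mathcal X$ with $\int_0^\infty|\partial_r\bar s|^2dr<\infty$ is unstable. In particular, Theorem~\ref{T:STABLE} is false if $a>1/2$ is used in Definition~\ref{D:PROFILE}.
\item The profile in Theorem~\ref{T:STABLE} admits a perturbation with $H^N$ norm at most $C/|\log\delta|$ that leads to breakdown.
\item The stable profiles are dense in $\mathcal X$, and the unstable ones contain a dense $G_\delta$ subset of $\mathcal X$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), condition \eqref{E:QUIET} holds for all $\eps$ once $r_0$ is large. For (2), take $r_0:=\max\{1/c_*,r_c+1\}$ and $\eps:=C_*/|\log\delta|$. Then $R_*=r_0/\delta$, and the left-hand side of \eqref{E:QUIET} is $O(\delta+\delta^2R_*^{1-2a})=O(\delta)$. For (3), the compactly supported profiles are dense in $\mathcal X$, and by Theorem~\ref{T:STABLE} each is a limit of stable profiles. For each integer $n\geq1/c_*$, the profiles that satisfy \eqref{E:QUIET} with $\eps=1/n$ for some $r_0\geq1/c_*$ form an open set that contains all compactly supported profiles. Every profile in the intersection of these sets is unstable.
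\end{proof}

\subsection{Proof of Theorem~\ref{T:BREAK}}
We show that two outgoing characteristics would have to meet. Constants in this proof depend only on the equation of state. For small $c_*$, on $[r_0-1,R_*]$ we have $\frac12\le\bar c,\bar Z\le2$ and $f(-1)\,\partial_pZ(\bar p,\bar s)\gtrsim1$. Let $b:=|\partial_r\bar s|+1/r$ on this interval and $b:=0$ elsewhere, so that $\|b\|_{L^2}^2\lesssim c_*$.

\medskip\noindent\textbf{Characteristic equations.}
We use the Lagrangian coordinates of Section~\ref{S:LAG} and view $p$ and $u$ as functions of $(t,r)$. Here $\varrho_0=\bar\varrho$. The characteristics are $dr/dt=\pm\mathfrak c$, where $\mathfrak c:=\zeta^{2/3}Z/\bar\varrho$. Along them,
\[
\frac1Z\frac{dp}{dr}\pm\frac{du}{dr}=\mp\frac{2J}{\zeta r}\,u .
\]
Define
\[
\sigma:=\int_{\bar p}^p\frac{d\tilde p}{Z(\tilde p,\bar s)},\qquad
w:=r\bar Z^{1/2}(\sigma+u),\qquad z:=r\bar Z^{1/2}(\sigma-u),\qquad
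g:=\frac1r-\frac12\partial_r\log\bar Z .
\]
At fixed $p$, the $r$-derivative of $\sigma$ is $-\sigma\,\partial_r\log\bar Z+O(\sigma^2|\partial_r\bar s|)$. Also, $J=1+O(\sigma)$. Hence, as long as $\sigma$ and $\zeta-1$ are small,
\begin{equation}\label{E:CHAR}
\frac{dw}{dr}=gz+O(E)\quad\text{(outgoing)},\qquad
\frac{dz}{dr}=gw+O(E)\quad\text{(incoming)},
\end{equation}
where $|g|\lesssim b$ and $E:=b\,(|\sigma|+|\zeta-1|)(|w|+|z|)$.

Let $\Gamma_0(t)$ and $\Gamma_1(t)$ be the outgoing characteristics that start at $r_0$ and $r_0-1$. By finite speed of propagation, the gas is at rest for $r\geq\Gamma_0(t)$. Thus the \emph{delay} $\theta:=t-\int_{r_0}^rdr/\bar c$ vanishes on $\Gamma_0$. Let $T_*:=\int_{r_0}^{R_*}dr/\bar c$, and suppose that the solution is classical on $[0,T_*]$. By uniqueness for ODEs, $\Gamma_1<\Gamma_0$, so $\theta>0$ on $\Gamma_1$.

\medskip\noindent\textbf{Bootstrap assumptions.}
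For $T\le T_*$, assume that
\begin{equation}\label{E:BOOT2}
|w|,|z|\le4\eps,\quad\theta\le4\qquad\text{on }\ \mathcal R_T:=\{0\le t\le T,\ \Gamma_1(t)\le r\le\Gamma_0(t)\}.
\end{equation}
Initially, $|w|=|z|\le\sqrt2\,\eps$ and $\theta\le2$. Under \eqref{E:BOOT2}, we have $\Gamma_0-\Gamma_1\le8$ and $|\sigma|+|u|\lesssim\eps/r$. A particle in $\mathcal R_T$ has been in motion only inside $\mathcal R_T$, and for a time at most $4$. Since $\partial_t\zeta^{1/3}=u/r$, it follows that $|\zeta-1|\lesssim\eps/r^2$ and $E\lesssim\eps^2b/r$.

The backward incoming characteristic from $(t,r)\in\mathcal R_T$ stays in $\mathcal R_T$ and has radial coordinate in $[r,r+8]$. It ends either on $\Gamma_0$, where $z=0$, or on $\{t=0\}$, and the latter requires $r\le r_0$. By \eqref{E:CHAR},
\begin{equation}\label{E:Z}
|z|\le2\eps\,1_{\{r\le r_0\}}+C\eps\,\tilde b(r),\qquad \tilde b(r):=\int_r^{r+8}b\,dr .
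\end{equation}
Here $\|\tilde b\|_{L^2}+\|\tilde b\|_{L^\infty}\lesssim c_*^{1/2}$. Along an outgoing characteristic in $\mathcal R_T$, the change in $w$ is therefore at most
\[
C\eps\int b\,\big(1_{\{r\le r_0\}}+\tilde b+r^{-1}\big)\,dr\lesssim c_*^{1/2}\eps .
\]
For small $c_*$, we conclude that $|w|,|z|\le3\eps$ on $\mathcal R_T$, and that $f(-1)w\geq\eps/2$ on $\Gamma_1$.

\medskip\noindent\textbf{The characteristics meet.}
Along $\Gamma_1$,
\[
\frac{d\theta}{dr}=\frac1{\mathfrak c}-\frac1{\bar c}
=-\frac{\partial_pZ(\bar p,\bar s)}{\bar c}\,\frac{w+z}{2r\bar Z^{1/2}}+O\Big(\frac\eps{r^2}\Big).
\]
By \eqref{E:Z} and Cauchy--Schwarz, $\int|z|\,dr/r\lesssim\eps$. Hence, for some constant $c_2>0$,
\[
\theta\le3-c_2\,\eps\log\frac r{r_0-1}\qquad\text{on }\Gamma_1 .
\]
At each time, $\theta$ is largest on $\Gamma_1$. We have thus strictly improved \eqref{E:BOOT2}, which therefore holds up to $T_*$. For large $C_*$, we have $\Gamma_1(T_*)\geq R_*-8\geq(r_0-1)e^{C_*/\eps}$. At that point, $\theta\le3-c_2C_*<0$. This contradicts $\theta>0$, so the solution is not classical on $[0,T_*]$. \qed

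\end{document}
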